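\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}

\title{Littlewood--Offord theorems for algebraic varieties\\ over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\FF$ be a field of characteristic $p\ne 2$, suppose that $a_1,\dots,a_n\in\FF^d$ include $b$ disjoint bases, and let $\xi_1,\dots,\xi_n$ be independent random signs. We prove that every algebraic variety $V$ of codimension $k$ satisfies
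\[\Pr(a_1\xi_1+\dots+a_n\xi_n\in V)\le \deg(V)\bigl(1/p+\sqrt{kd/b}\bigr)^k,\]
where $1/p$ is read as zero in characteristic zero. Apart from the factor $\sqrt{kd}$, this has the right order in all parameters at once. The order $b^{-k/2}$ was previously known for complex varieties of fixed degree in fixed dimension. We also treat arbitrary independent summands, extending Kesten's inequality from points to varieties. Both results come from a comparison theorem that bounds the probability of hitting a variety by its degree times a product of one-dimensional probabilities.
\end{abstract}

\section{Introduction}

Let $\xi_1,\dots,\xi_n$ be independent Rademacher random variables (each uniform on $\{-1,1\}$), and let $X=a_1\xi_1+\dots+a_n\xi_n$ for some coefficients $a_1,\dots,a_n$. The Littlewood--Offord problem asks how likely $X$ can be to land in a prescribed small set. For nonzero real coefficients, Erd\H os~\cite{Erd45} sharpened an estimate of Littlewood and Offord~\cite{LO43} and showed that each value is taken with probability $O(1/\sqrt n)$. Over the field $\FF_p$ the corresponding bound is $1/p+O(1/\sqrt n)$ (see for example \cite{NW22}).

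For coefficients in $\RR^d$, a natural assumption is that $a_1,\dots,a_n$ \emph{include $b$ disjoint bases}, meaning that there are $b$ disjoint sets of indices each giving a basis of the whole space. A theorem of Hal\'asz~\cite{Hal77} then shows that $X$ lies in any affine subspace of codimension $k$ with probability $O_k(b^{-k/2})$. See Ferber, Jain and Zhao~\cite{FJZ22} for the dependence on $k$.

Fox, Kwan and Spink~\cite{FKS23} began the systematic study of curved target sets. They proved the bound $n^{-1/2+o(1)}$ for sets which are definable in an o-minimal structure and contain no line segment, and conjectured the bound $O(1/\sqrt n)$. Kwan and Sauermann~\cite{KS25} needed a version of Hal\'asz' theorem for quadrics in their solution of the quadratic Littlewood--Offord problem, and they conjectured that the bound $O(b^{-k/2})$ holds for every variety of codimension $k$. Grebennikov and Kwan~\cite{GK25} proved this for complex varieties, with an unspecified constant depending on the degree and on $d$. They also proved the semi-algebraic case of the conjecture in \cite{FKS23}. Their argument combines inverse Littlewood--Offord theory with estimates for integer points on varieties.

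For hypersurfaces one can also use the polynomial Littlewood--Offord problem~\cite{MNV16}, in which the optimal order was recently obtained (see \cite{Gre26}, and the proof of the Gotsman--Linial conjecture in \cite{OAI26}). The resulting anti-concentration bounds grow exponentially with the degree.

All of these nonlinear results are over $\RR$ or $\CC$, and they say nothing when the degree is a small power of $n$. Compare this with the Schwartz--Zippel lemma~\cite{Sch80,Zip79}. In its form for varieties, it says that a uniformly random point of a grid with side $r$ lies on a variety $V$ of codimension $k$ with probability at most $\deg(V)r^{-k}$. Much of its usefulness comes from the fact that it holds for every field, degree and dimension.

\begin{qu}\label{qu:main}
If $a_1,\dots,a_n$ include $b$ disjoint bases over a field of characteristic $p$, does $X$ obey the Schwartz--Zippel inequality for a grid with side about $\min(p,\sqrt b)$?
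\end{qu}

We show that it does, at the cost of a factor $\sqrt{kd}$ in the side length. Throughout, $\FF$ is a field, $K$ is its algebraic closure and $p$ is its characteristic. In characteristic zero we take $p=\infty$, so that $1/p=0$. A \emph{variety} is the common zero set in $K^d$ of a family of polynomials. It need not be irreducible, and its \emph{degree} is the sum of the degrees of its irreducible components. We always assume $1\le k\le d$.

\begin{thm}\label{thm:main}
Let $p\ne2$, and suppose that $a_1,\dots,a_n\in\FF^d$ include $b\ge1$ disjoint bases. Let $X=a_1\xi_1+\dots+a_n\xi_n$ for independent Rademacher $\xi_1,\dots,\xi_n$. Then every variety $V\subseteq K^d$ of codimension at least $k$ satisfies
\[\Pr(X\in V)\le\deg(V)\left(\frac1p+\sqrt{\frac{kd}{b}}\right)^k.\]
\end{thm}

To see how sharp this is, take $b$ copies of the standard basis, and let $V$ be a union of $\Delta$ translates of a coordinate subspace of codimension $k$. There is an absolute constant $c>0$ such that, whenever $\Delta\le(c\min(p,\sqrt b))^k$, the most likely translates give $\Pr(X\in V)\ge\Delta(c/p+c/\sqrt b)^k$. If $p$ is finite, $\Delta\le p^k$ and $b\to\infty$, then both sides of the inequality in Theorem~\ref{thm:main} tend to $\Delta p^{-k}$.

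In characteristic zero with $d$ and $\deg(V)$ fixed, the order of magnitude in Theorem~\ref{thm:main} is the theorem of Grebennikov and Kwan. To our knowledge the result is new in positive characteristic, and also when the degree or the dimension grows polynomially in $b$. For example, it shows that in fixed dimension and characteristic zero, a hypersurface capturing half the mass of $X$ must have degree $\Omega(\sqrt b)$, which is the correct threshold. For a high-dimensional example, the $m\times m$ matrices with corank at least $r$ form a variety of codimension $r^2$ and degree at most $m^{r^2}$. So a matrix-valued $X$ has corank at least $r$ with probability at most $(m/p+m^2r/\sqrt b)^{r^2}$.

If we only know that the coefficients are nonzero, we obtain the algebraic case of the Fox--Kwan--Spink conjecture in every characteristic other than two, with an explicit constant.

\begin{cor}\label{cor:lines}
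Let $p\ne 2$, and let $V\subseteq K^d$ be a variety which contains no line $x+Ka$ with $x,a\in\FF^d$ and $a\ne0$. Then for all nonzero $a_1,\dots,a_n\in\FF^d$,
\[\Pr(a_1\xi_1+\dots+a_n\xi_n\in V)\le\deg(V)\left(\frac1p+\frac d{\sqrt n}\right).\]
\end{cor}

We have not been able to remove the dependence on $d$ from Theorem~\ref{thm:main}. We return to this in Section~\ref{sec:concluding}.

\subsection{General summands and Kesten's inequality}

When the summands are already well spread, one wants a bound which benefits both from this and from the number of summands. For point probabilities such a bound is due to Kesten~\cite{Kes69}: if $n$ independent real random variables each have all atoms of mass at most $\kappa\le1/2$, then their sum has atoms of mass $O(\kappa/\sqrt n)$. To extend this to varieties, we measure spread by the best constant in the Schwartz--Zippel inequality.

\begin{defn}
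The \emph{algebraic concentration} of a finitely supported random vector $Y\in\FF^d$ is
\[\kappa(Y)=\sup_f\frac{\Pr(f(Y)=0)}{\deg f},\]
where $f$ ranges over the nonconstant polynomials in $d$ variables over $K$.
\end{defn}

For $d=1$ this is the largest point probability of $Y$. If $Y$ is uniform on a grid with side $r$, or on an invertible affine image of one, then $\kappa(Y)=1/r$.

\begin{thm}\label{thm:kesten}
There is an absolute constant $C$ such that the following holds. Let $Y_1,\dots,Y_n\in\FF^d$ be independent finitely supported random vectors with $\kappa(Y_i)\le\kappa\le1/2$ for all $i$, and suppose that $n\ge2k$. Then every variety $V\subseteq K^d$ of codimension at least $k$ satisfies
\[\Pr(Y_1+\dots+Y_n\in V)\le\deg(V)\left(\frac2p+Cd\kappa\sqrt{\frac kn}\right)^k.\]
\end{thm}

The assumption only concerns hypersurfaces, but the conclusion has the full exponent in every codimension. In characteristic zero and fixed dimension the bound is $O(\deg(V)(\kappa/\sqrt n)^k)$, which is attained by uniform distributions on integer grids. We are not aware of an earlier result of this kind, even for complex varieties of fixed degree. Some lower bound on $n$ is needed, because each $Y_i$ may have an atom of mass comparable to $\kappa$.

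\subsection{A comparison theorem}

Theorems~\ref{thm:main} and~\ref{thm:kesten} are both proved by comparison with sums of integer-valued random variables.

\begin{defn}\label{def:unisolvent}
For an integer $r\ge0$, a finite set $P\subseteq K^d$ is \emph{$r$-unisolvent} if every function $P\to K$ is the restriction of exactly one polynomial of degree at most $r$. We write $\nu_r$ for the distribution of $\alpha_1-\alpha_0$, where $(\alpha_0,\dots,\alpha_d)$ is uniform among the sequences of nonnegative integers with sum $r$.
\end{defn}

So a $0$-unisolvent set is a single point, and a $1$-unisolvent set consists of $d+1$ affinely independent points.

\begin{thm}\label{thm:comparison}
For $1\le i\le n$, let $U_i$ be uniform on an $r_i$-unisolvent set $P_i\subseteq K^d$ and let $Z_i$ have distribution $\nu_{r_i}$, all independently. Let $I_1,\dots,I_k$ be disjoint subsets of $\{1,\dots,n\}$. Then every variety $V\subseteq K^d$ of codimension at least $k$ satisfies
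\[\Pr(U_1+\dots+U_n\in V)\le\deg(V)\prod_{j=1}^k\Biggl(\frac2p+\Pr\Bigl(\sum_{i\in I_j}Z_i\in\{0,1\}\Bigr)\Biggr).\]
If every $r_i$ is at most $1$, then $2/p$ can be replaced by $1/p$.
\end{thm}

\subsection{Changing the direction of a summand}

Suppose that we could choose the directions of the summands. We would pick a $k$-dimensional subspace whose translates each meet $V$ in at most $\deg(V)$ points, and make the summands in $I_j$ point along its $j$th axis. The problem would then separate into $k$ one-dimensional problems. Conditioning cannot achieve this, since the sets $P_i$ may have no directions in common.

It does become possible after shrinking each $P_i$ to a non-reduced point. We encode a finite distribution as a module over the polynomial ring $S=K[y_1,\dots,y_d]$, so that probabilities become normalised dimensions. Shrinking can only increase these dimensions. An $r$-unisolvent set shrinks to the module $S/(y_1,\dots,y_d)^{r+1}$, which is invariant under all linear changes of coordinates. It can therefore be cut into pieces that point in any direction we like. Here the role of conditioning is played by a chain of submodules. The one-dimensional problem that remains is to count the Jordan blocks of a tensor product.

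There is one obstacle. The shrinking also degenerates $V$, and unless the projective closure of $V$ is arithmetically Cohen--Macaulay, a transverse slice of the limit can have length greater than $\deg(V)$. We remove this excess by twisting with a high power of the Frobenius map. For this reason the proof takes place in positive characteristic, even when $\FF=\RR$.

Several of the ingredients are familiar from other settings. The passage from a finite set to a non-reduced point is standard in polynomial interpolation (see de Boor and Ron~\cite{dBR90}). Counting Jordan blocks is the linear-algebraic form of the chain decompositions in the linear Littlewood--Offord problem (see Kleitman~\cite{Kle70} and Stanley~\cite{Sta80}). The length estimates for Frobenius powers go back to Kunz~\cite{Kun69} and Monsky~\cite{Mon83}. Their use as a substitute for the Cohen--Macaulay property underlies the lim Cohen--Macaulay sequences of Bhatt, Hochster and Ma (see \cite{Ma23}).

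\section{Preliminaries on modules}\label{sec:modules}

Let $S=K[y_1,\dots,y_d]$ and $\mm=(y_1,\dots,y_d)$. Dimensions of modules are always taken over $K$. A \emph{finite module} is a nonzero $S$-module of finite dimension, and the \emph{trivial module} is $K=S/\mm$.

The \emph{convolution} $M*M'$ of two finite modules is the space $M\otimes_KM'$, with $y_j$ acting as $y_j\otimes1+1\otimes y_j$. Up to isomorphism, this operation is associative and commutative, and the trivial module is its identity. For a finite module $M$ and a finitely generated $S$-module $N$, define
\[\mu_N(M)=\frac{\dim(M\otimes_SN)}{\dim M},\qquad\gamma(M)=\mu_K(M)=\frac{\dim(M/\mm M)}{\dim M}.\]
For motivation, a finite multiset of points in $K^d$ gives a module, namely the direct sum of the residue fields at those points. Convolution then corresponds to adding independent uniform elements of two multisets. If $N$ is the coordinate ring of $V$, then $\mu_N(M)$ is the probability of lying in $V$.

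\begin{defn}
Let $0=M_0\subsetneq M_1\subsetneq\dots\subsetneq M_t=M$ be a chain of submodules of a finite module $M$. Choose an index $i$ with probability $\dim(M_i/M_{i-1})/\dim M$, and let $Q=M_i/M_{i-1}$. We say that $M$ \emph{breaks into} the random module $Q$.
\end{defn}

A graded finite module always breaks into the trivial module: add the elements of a homogeneous basis one at a time, in decreasing order of degree.

\begin{lem}\label{lem:break}
\begin{enumerate}
\item[(a)] If $M$ breaks into $Q$, then $\mu_N(M)\le\E\,\mu_N(Q)$ for every finitely generated $N$.
\item[(b)] If $M$ and $M'$ break into $Q$ and $Q'$, then $M*M'$ breaks into $Q*Q'$, with $Q$ and $Q'$ independent.
\item[(c)] If $N$ is a graded finite module, then $\mu_N(M)\le\dim(N)\gamma(M)$ for every finite module $M$.
\end{enumerate}
\end{lem}

\begin{proof}
The tensor product over $S$ is right exact, so $\dim(M\otimes_SN)\le\sum_i\dim((M_i/M_{i-1})\otimes_SN)$. Dividing by $\dim M$ gives (a). The same argument, applied to a chain in $N$ with trivial quotients, gives (c). For (b), the modules $M_i*M'$ form a chain in $M*M'$ with quotients $(M_i/M_{i-1})*M'$. Refine each step using the chain in $M'$, and note that dimensions multiply.
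\end{proof}

For $l\ge1$ and $1\le j\le d$, let $J_l^{(j)}$ be the module $K[t]/(t^l)$, on which $y_j$ acts as multiplication by $t$ and the other variables act as zero. Its probabilistic counterpart is the uniform distribution on the $l$ integers $-(l-1),-(l-3),\dots,l-1$. We write $W_l$ for a random variable with this distribution. If $\Lambda$ is a random positive integer, then $W_\Lambda$ denotes the corresponding mixture.

The next lemma is where we get to choose the direction of a summand.

\begin{lem}\label{lem:direction}
For every $r\ge0$ there is a random integer $\Lambda\in\{1,\dots,r+1\}$ such that $S/\mm^{r+1}$ breaks into $J^{(j)}_\Lambda$ for each $j$, and $W_\Lambda$ has distribution $\nu_r$. Moreover, every atom of $\nu_r$ has mass at most $d/(r+d)$.
\end{lem}

\begin{proof}
By symmetry we may take $j=1$. The monomials $y_1^{\alpha_1}\cdots y_d^{\alpha_d}$ of degree at most $r$ form a basis of $S/\mm^{r+1}$. Group them according to $(\alpha_2,\dots,\alpha_d)$, and add the groups one at a time in decreasing order of $\alpha_2+\dots+\alpha_d$. This gives a chain of submodules. Writing $\alpha_0=r-\alpha_1-\dots-\alpha_d$, the group of a given monomial contributes the quotient $J^{(1)}_{\alpha_0+\alpha_1+1}$.

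Choosing a quotient with probability proportional to its dimension is the same as choosing the group of a uniformly random monomial. So we can take $\Lambda=\alpha_0+\alpha_1+1$, with $(\alpha_0,\dots,\alpha_d)$ as in Definition~\ref{def:unisolvent}. Given $\Lambda=l$, the difference $\alpha_1-\alpha_0$ is distributed as $W_l$. Finally, each atom of $W_\Lambda$ has mass at most $\E[1/\Lambda]$. This is the number of groups divided by the number of monomials, namely $\binom{r+d-1}{d-1}/\binom{r+d}{d}=d/(r+d)$.
\end{proof}

\section{The one-dimensional problem}\label{sec:jordan}

In this section $p$ is finite, and we fix one direction $j$ and write $J_l=J_l^{(j)}$. We first recall the Clebsch--Gordan rule, in a range where the characteristic does not interfere. We include a proof for completeness.

\begin{lem}\label{lem:CG}
If $l+l'-1\le p$, then $J_l*J_{l'}$ breaks into $J_\Lambda$, for a random integer $\Lambda$ such that $W_\Lambda$ is distributed as a sum of independent copies of $W_l$ and $W_{l'}$.
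\end{lem}

\begin{proof}
We claim that $J_l*J_{l'}$ has a chain with quotients $J_{l+l'-1},J_{l+l'-3},\dots,J_{|l-l'|+1}$. This is clear if $l=1$ or $l'=1$. Otherwise, identify $J_l*J_{l'}$ with $K[s,t]/(s^l,t^{l'})$, on which $y_j$ acts as $s+t$. The operator $\partial_s-\partial_t$ commutes with multiplication by $s+t$, so it induces a homomorphism of modules
\[K[s,t]/(s^l,t^{l'})\to K[s,t]/(s^{l-1},t^{l'-1}).\]
The target is spanned by the polynomials $(s+t)^ut^v$ with $u+v\le l+l'-4$. Such a polynomial is the image of $-(s+t)^ut^{v+1}/(v+1)$, where $v+1<p$. So the homomorphism is surjective, and its kernel has dimension $l+l'-1$.

The kernel contains all powers of $s+t$. Since $l+l'-2<p$, we have $(s+t)^{l+l'-2}=\binom{l+l'-2}{l-1}s^{l-1}t^{l'-1}\ne0$. The kernel is therefore a copy of $J_{l+l'-1}$. The quotient is $J_{l-1}*J_{l'-1}$, and the claim follows by induction.

Similarly, write the $ll'$ sums of a value of $W_l$ and a value of $W_{l'}$ in an $l\times l'$ array, with rows and columns in increasing order. The first row and last column together contain each value of $W_{l+l'-1}$ once, and what is left is the array for $l-1$ and $l'-1$. So the sum is a mixture of $W_{l+l'-1},W_{l+l'-3},\dots,W_{|l-l'|+1}$, with the same weights as in our chain.
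\end{proof}

\begin{lem}\label{lem:one-dim}
For positive integers $l_1,\dots,l_m$ and independent $W_{l_1},\dots,W_{l_m}$, we have
\[\gamma(J_{l_1}*\dots*J_{l_m})\le\frac2p+\Pr\bigl(W_{l_1}+\dots+W_{l_m}\in\{0,1\}\bigr).\]
If $l_2,\dots,l_m\le2$, then $2/p$ can be replaced by $1/p$.
\end{lem}

\begin{proof}
We use induction on $m$. The case $m=0$ is trivial, and for $m=1$ we have $\gamma(J_l)=1/l=\Pr(W_l\in\{0,1\})$. Let $m\ge2$.

If $l_1+l_2-1\le p$, then Lemmas~\ref{lem:break} and~\ref{lem:CG} bound the left side by $\E\,\gamma(J_\Lambda*J_{l_3}*\dots*J_{l_m})$. We apply the inductive hypothesis to each outcome of $\Lambda$ and average.

Otherwise, $l=\max(l_1,l_2)$ is greater than $p/2$, and if $l_2\le2$ then $l\ge p$. Keep one factor $J_l$ and break all the others into trivial modules. By Lemma~\ref{lem:break}, the left side is at most $\gamma(J_l)=1/l$.
\end{proof}

\section{From varieties to modules}\label{sec:frobenius}

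In this section we relate the probability of hitting a variety to the quantity $\gamma$. We embed $K^d$ in projective space by $v\mapsto(1:v)$, with homogeneous coordinates $y_0,y_1,\dots,y_d$.

\begin{prop}\label{prop:frobenius}
Suppose that $p$ is finite. Let $V\subseteq K^d$ be an irreducible variety of dimension $\ell$, whose projective closure has no point with $y_0=y_1=\dots=y_\ell=0$. Let $U_1,\dots,U_n$ be as in Theorem~\ref{thm:comparison}, and suppose that
\[A=(S/\mm^{r_1+1})*\dots*(S/\mm^{r_n+1})\]
breaks into a random module $Q$ on which $y_1,\dots,y_\ell$ always act as zero. Then
\[\Pr(U_1+\dots+U_n\in V)\le\deg(V)\,\E\,\gamma(Q).\]
\end{prop}

Let $T=K[y_0,\dots,y_d]$, and for $v\in K^d$ let $\nn_v=(y_0-1,y_1-v_1,\dots,y_d-v_d)$ be the maximal ideal of $T$ at the point $(1,v)$. The following lemma supplies the modules that we use in place of the homogeneous coordinate ring of $V$.

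\begin{lem}\label{lem:frobenius}
Let $V$ be as in Proposition~\ref{prop:frobenius}. For each power $q$ of $p$ there is a finitely generated graded $T$-module $N$, with degrees in $\frac1q\ZZ_{\ge0}$, such that:
\begin{enumerate}
\item[(a)] $\dim(N/\nn_vN)\ge q^{\ell+1}$ for every $v\in V$, and
\item[(b)] $\dim(N/(y_0,\dots,y_\ell)N)\le\deg(V)q^{\ell+1}+O_V(q^\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the homogeneous coordinate ring of the projective closure of $V$. It is a graded quotient of $T$, and a domain of Krull dimension $\ell+1$. Let $N$ be the additive group of $B$, with $f\in T$ acting as multiplication by $f^q$, and give degree $i/q$ to the forms of degree $i$. Since $K$ is perfect, $N$ is generated by the monomials whose exponents are all less than $q$.

As a module over $B$, the rank of $N$ is $[L:L^q]$, where $L$ is the fraction field of $B$. This equals $q^{\ell+1}$, because $L$ is finitely generated with transcendence degree $\ell+1$ over a perfect field. For $v\in V$, the ideal $\nn_v$ gives a maximal ideal of $B$. By Nakayama's lemma, the localisation of $N$ at this ideal is generated by $\dim(N/\nn_vN)$ elements. This number is at least the rank, which proves (a).

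For (b), note that $N/(y_0,\dots,y_\ell)N$ is the space $B/(y_0^q,\dots,y_\ell^q)B$, with scalars acting through the automorphism $c\mapsto c^q$ of $K$. The two spaces therefore have the same dimension. By our assumption on $V$, the polynomial ring $B_0=K[y_0,\dots,y_\ell]$ is a Noether normalisation of $B$, so $B$ is a finitely generated $B_0$-module of rank $\deg(V)$. Hence $B$ has a free $B_0$-submodule of rank $\deg(V)$ whose quotient is an image of $(B_0/(f))^s$, for some nonzero $f\in B_0$ and some $s$. Both are independent of $q$.

The space $B_0/(f,y_0^q,\dots,y_\ell^q)$ is spanned by the monomials which have all exponents less than $q$ and are not divisible by the leading monomial of $f$. There are at most $\deg(f)q^\ell$ of these. It follows that
\[\dim\bigl(B/(y_0^q,\dots,y_\ell^q)B\bigr)\le\deg(V)q^{\ell+1}+s\deg(f)q^\ell.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frobenius}]
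Let $E_i$ be the quotient of $T$ by the ideal generated by the forms which vanish at $(1,v)$ for all $v\in P_i$. Setting $y_0=1$ gives the ring of functions on $P_i$, so
\[E_i/(y_0-1)E_i\cong\bigoplus_{v\in P_i}T/\nn_v.\]
Since $P_i$ is $r_i$-unisolvent, the ideal defining $E_i$ has no nonzero form of degree at most $r_i$. Also, each form of degree $r_i+1$ in $y_1,\dots,y_d$ agrees on $P_i$ with a polynomial of degree at most $r_i$, so in $E_i$ it is a multiple of $y_0$. This shows that
\[E_i/y_0E_i\cong S/\mm^{r_i+1}.\]

Let $E$ be the tensor product of $E_1,\dots,E_n$ over $K[y_0]$. We make it a graded $T$-module by letting each of $y_1,\dots,y_d$ act as the sum of its actions on the $n$ factors. Then
\[E/y_0E\cong A,\qquad E/(y_0-1)E\cong\bigoplus_{v_1\in P_1,\dots,v_n\in P_n}T/\nn_{v_1+\dots+v_n}.\]
Both of these have dimension $|P_1|\cdots|P_n|$, because $|P_i|=\dim(S/\mm^{r_i+1})$.

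Now take $N$ from Lemma~\ref{lem:frobenius}, and let $G=E\otimes_TN$. This is graded by $\frac1q\ZZ_{\ge0}$, and $y_0$ raises degrees by one. Choose homogeneous elements of $G$ whose images form a basis of $G/y_0G$. By induction on degree they generate $G$ over $K[y_0]$, so their images also span $G/(y_0-1)G$. That is,
\begin{equation}\label{eq:semicontinuity}
\dim(G/(y_0-1)G)\le\dim(G/y_0G).
\end{equation}
The space on the left is the direct sum of the spaces $N/\nn_{v_1+\dots+v_n}N$. The space on the right is $A\otimes_SN_0$, where $N_0=N/y_0N$. Dividing \eqref{eq:semicontinuity} by $\dim A$, and using Lemma~\ref{lem:frobenius}(a) and Lemma~\ref{lem:break}(a), we get
\[q^{\ell+1}\Pr(U_1+\dots+U_n\in V)\le\mu_{N_0}(A)\le\E\,\mu_{N_0}(Q).\]
Since $y_1,\dots,y_\ell$ act as zero on $Q$, we have $Q\otimes_SN_0\cong Q\otimes_S\overline N$, where $\overline N=N/(y_0,\dots,y_\ell)N$. This is a graded finite module, so Lemma~\ref{lem:break}(c) and Lemma~\ref{lem:frobenius}(b) give
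\[q^{\ell+1}\Pr(U_1+\dots+U_n\in V)\le\bigl(\deg(V)q^{\ell+1}+O_V(q^\ell)\bigr)\,\E\,\gamma(Q).\]
The random module $Q$ does not depend on $q$. Divide by $q^{\ell+1}$ and let $q\to\infty$.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:comparison}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
By a union bound over components, we may assume that $V$ is irreducible, of dimension $\ell\le d-k$.

First suppose that $p$ is finite. The projective closure of $V$ meets the hyperplane $y_0=0$ in a set of dimension less than $\ell$ (which is empty if $\ell=0$). So $\ell$ generic linear forms in $y_1,\dots,y_d$ have no common zero on this set. After a linear change of coordinates on $K^d$, which preserves unisolvence, $V$ satisfies the assumption of Proposition~\ref{prop:frobenius}.

For $i\in I_j$, use Lemma~\ref{lem:direction} to break $S/\mm^{r_i+1}$ into $J_{\Lambda_i}^{(\ell+j)}$. For $i$ outside $I_1\cup\dots\cup I_k$, break it into the trivial module. By Lemma~\ref{lem:break}(b), the module $A$ breaks into $Q=Q_1*\dots*Q_k$, where $Q_j$ is the convolution of the modules $J_{\Lambda_i}^{(\ell+j)}$ for $i\in I_j$, and the $\Lambda_i$ are independent.

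The variable $y_{\ell+j}$ acts only on the factor $Q_j$, and all variables other than $y_{\ell+1},\dots,y_{\ell+k}$ act as zero. So $Q/\mm Q$ is the tensor product of the spaces $Q_j/\mm Q_j$, and $\gamma(Q)=\gamma(Q_1)\cdots\gamma(Q_k)$. Proposition~\ref{prop:frobenius} and independence now give
\[\Pr(U_1+\dots+U_n\in V)\le\deg(V)\prod_{j=1}^k\E\,\gamma(Q_j).\]
Apply Lemma~\ref{lem:one-dim} to each outcome of $Q_j$. Since $W_{\Lambda_i}$ has distribution $\nu_{r_i}$, averaging gives
\[\E\,\gamma(Q_j)\le\frac2p+\Pr\Bigl(\sum_{i\in I_j}Z_i\in\{0,1\}\Bigr).\]
If every $r_i$ is at most $1$ then every $\Lambda_i$ is at most $2$, so we may use $1/p$ in place of $2/p$.

Now suppose that the characteristic is zero, and fix a positive integer $h$. Take a finitely generated subring $\mathcal O\subseteq K$ which contains $1/h!$, the coordinates of all points of the sets $P_i$, and the coefficients of a set of generators for the homogeneous ideal of the closure of $V$. Each $P_i$ is unisolvent because a certain determinant is nonzero, and we include the inverses of these determinants in $\mathcal O$.

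We use two standard facts about a projective scheme over a finitely generated domain. After inverting one nonzero element of the domain, all fibres have the same Hilbert polynomial (by generic flatness, \cite[Th\'eor\`eme~6.9.1]{EGA}). After inverting another, all fibres are geometrically integral, provided that the generic fibre is (\cite[Th\'eor\`eme~9.7.7]{EGA}). So, after enlarging $\mathcal O$, the reduction of the closure of $V$ modulo any maximal ideal of $\mathcal O$ is geometrically integral, with dimension $\ell$ and degree $\deg(V)$.

Fix a maximal ideal. Its residue field is finite, with characteristic greater than $h$. Reduction maps each $P_i$ bijectively onto an $r_i$-unisolvent set, and if $v_1+\dots+v_n\in V$ then the reduced sum lies in the reduction of $V$. The positive characteristic case therefore gives the desired inequality with $h$ in place of $p$. Let $h\to\infty$.
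\end{proof}

\section{Rademacher sums}\label{sec:rademacher}

In this section we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:lines}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g=\lfloor b/k\rfloor$. We prove the slightly stronger inequality
\begin{equation}\label{eq:stronger}
\Pr(X\in V)\le\deg(V)\left(\frac1p+\sqrt{\frac d{g+1}}\right)^k,
\end{equation}
which also holds (trivially) when $b=0$. Condition on the signs of the vectors outside the $b$ bases. This only translates $V$.

Consider one of the bases, say $a_1,\dots,a_d$. Choose $\eta\in\{-1,1\}^d$ uniformly. Let $P$ consist of $\eta_1a_1+\dots+\eta_da_d$ and the $d$ points obtained from it by changing one sign. Since $p\ne2$, the set $P$ is $1$-unisolvent. Changing a fixed sign preserves the distribution of $\eta$, so a uniform point of the random set $P$ is distributed as $\xi_1a_1+\dots+\xi_da_d$.

Do this independently for each basis, and condition on the resulting sets $P_1,\dots,P_b$. Theorem~\ref{thm:comparison}, with $k$ disjoint index sets of size $g$, gives
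\[\Pr(X\in V)\le\deg(V)\Bigl(\frac1p+\Pr\bigl(Z_1+\dots+Z_g\in\{0,1\}\bigr)\Bigr)^k,\]
where the $Z_i$ are independent with distribution $\nu_1$. That is, each $Z_i$ is a random sign with probability $\theta=2/(d+1)\ge1/d$, and is zero otherwise.

Let $m$ be the number of nonzero terms among $Z_1,\dots,Z_g$. Given $m$, the sum lies in $\{0,1\}$ with probability $2^{-m}\binom m{\lfloor m/2\rfloor}\le(m+1)^{-1/2}$. Also,
\[\E\frac1{m+1}=\int_0^1\E(1-t)^m\,dt=\int_0^1(1-\theta t)^g\,dt\le\frac1{(g+1)\theta}\le\frac d{g+1}.\]
Now \eqref{eq:stronger} follows from the Cauchy--Schwarz inequality, and it implies the theorem because $g+1\ge b/k$.
\end{proof}

For Corollary~\ref{cor:lines} we need the base packing theorem of Edmonds~\cite{Edm65}. It says that a finite sequence of vectors in a space $H$ includes $b$ disjoint bases of $H$ if and only if, for every subspace $H'\subseteq H$, at least $b(\dim H-\dim H')$ of the vectors lie outside $H'$.

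\begin{proof}[Proof of Corollary~\ref{cor:lines}]
Choose a nonzero subspace $H\subseteq\FF^d$ which maximises $\delta=|\{i:a_i\in H\}|/\dim H$. Then $\delta\ge n/d$. Each subspace $H'\subseteq H$ contains at most $\delta\dim H'$ of the $a_i$ (for $H'=0$ this uses that the $a_i$ are nonzero). By Edmonds' theorem, the vectors in $H$ include $b=\lfloor n/d\rfloor$ disjoint bases of $H$.

Condition on the signs of the vectors outside $H$, and let $x\in\FF^d$ be their signed sum. Let $H_K$ be the $K$-span of $H$. By assumption, $(V-x)\cap H_K$ is a proper subvariety of $H_K$. By B\'ezout's inequality~\cite[Theorem~1]{Hei83}, its degree is at most $\deg(V)$. Apply \eqref{eq:stronger} inside $H$ with $k=1$, and note that $\dim H/(b+1)\le d^2/n$.
\end{proof}

\section{General summands}\label{sec:general}

In this section we prove Theorem~\ref{thm:kesten}. We use the following form of Kesten's inequality.

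\begin{thm}[{\cite[Theorem~2]{Kes69}}]\label{thm:kesten-classical}
If $m$ independent real random variables each have all atoms of mass at most $a<1$, then every atom of their sum has mass $O\bigl(a/\sqrt{(1-a)m}\bigr)$, with an absolute implied constant.
\end{thm}

We also need to write a general distribution as a mixture of uniform distributions on unisolvent sets.

\begin{lem}\label{lem:mixture}
Let $Y\in\FF^d$ be a finitely supported random vector. There is a random pair $(R,P)$, in which $P$ is an $R$-unisolvent set, such that a uniform point of $P$ is distributed as $Y$, and $\Pr(R<r)\le r\kappa(Y)$ for every integer $r\ge1$.
\end{lem}

\begin{proof}
Let $r_0$ be the size of the support of $Y$. The support is covered by $r_0$ hyperplanes, so $r_0\kappa(Y)\ge1$, and we only need to consider $r\le r_0$.

Start with the distribution of $Y$, and run stages $r=r_0,r_0-1,\dots,0$ as follows. Suppose that no nonzero polynomial of degree at most $r$ vanishes on the support of the remaining measure. Then the evaluations at points of this support span the dual of the space of such polynomials, so the support contains an $r$-unisolvent set $P$. Subtract the largest multiple of the uniform distribution on $P$ which leaves a nonnegative measure, and assign the removed mass to the pair $(r,P)$. Repeat this for as long as possible. The support shrinks each time, so the stage ends.

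At the end of stage $r$, the remaining measure lives on the zero set of a nonzero polynomial of degree at most $r$. Its mass is therefore at most $r\kappa(Y)$. In particular nothing remains after stage $0$, so the mass remaining after stage $r$ equals $\Pr(R<r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kesten}]
Apply Lemma~\ref{lem:mixture} independently to each $Y_i$, obtaining pairs $(R_i,P_i)$. Let $m=\lfloor n/(2k)\rfloor\ge n/(4k)$. Fix $km$ disjoint pairs of indices, and divide them into $k$ batches of $m$ pairs. From each pair in the $j$th batch, put into $I_j$ the index $i$ with the larger value of $R_i$ (taking the first in case of a tie).

Condition on all the $(R_i,P_i)$ and apply Theorem~\ref{thm:comparison}. The $j$th factor in the resulting bound depends only on the $j$th batch, so the factors are independent. After averaging, it suffices to show that for each batch
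\begin{equation}\label{eq:batch}
\Pr\bigl(Z_1^*+\dots+Z_m^*\in\{0,1\}\bigr)=O(d\kappa/\sqrt m).
\end{equation}
Here the $Z_i^*$ are independent, and each has a mixture distribution $\nu_{R^*}$, where $R^*$ is the larger of the two values of $R$ in the corresponding pair. In particular, $\Pr(R^*<r)\le(\kappa r)^2$ for all $r\ge1$.

By Lemma~\ref{lem:direction}, the atoms of $\nu_{R^*}$ have mass at most $\E[d/(R^*+d)]$. With $s=\lfloor1/\kappa\rfloor$, we have
\[\E\frac d{R^*+d}=\sum_{r\ge1}\frac{d\,\Pr(R^*<r)}{(r+d-1)(r+d)}\le sd\kappa^2+\frac d{s+d}\le2d\kappa,\]
where we used $\Pr(R^*<r)\le(\kappa r)^2$ for $r\le s$ and $\Pr(R^*<r)\le1$ for $r>s$. If $d\kappa\le1/4$, then Theorem~\ref{thm:kesten-classical} with $a=2d\kappa$ gives \eqref{eq:batch}.

Suppose instead that $d\kappa>1/4$, and let $r=\lfloor1/(2\kappa)\rfloor$. Since $\kappa\le1/2$ we have $r\ge1/(4\kappa)$, and also $\Pr(R^*\ge r)\ge3/4$. Hence
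\[1-\E\frac d{R^*+d}\ge\frac34\cdot\frac r{r+d}\ge\frac3{4(1+4d\kappa)}\ge\frac3{32d\kappa}.\]
Theorem~\ref{thm:kesten-classical} with $a=1-3/(32d\kappa)$ bounds the left side of \eqref{eq:batch} by $O(\sqrt{d\kappa/m})$. This is again $O(d\kappa/\sqrt m)$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Theorem~\ref{thm:main} answers Question~\ref{qu:main} up to the factor $\sqrt{kd}$, which we expect to be unnecessary.

\begin{conjecture}\label{conj:dimension-free}
In the setting of Theorem~\ref{thm:main}, we have $\Pr(X\in V)\le\deg(V)(1/p+C/\sqrt b)^k$ for an absolute constant $C$.
\end{conjecture}

For real affine subspaces this follows from \cite{FJZ22}. In our proof, the factor $\sqrt k$ is lost because each basis serves only one of the $k$ directions. The factor $\sqrt d$ is lost because a linear form has rank one on the $(d+1)$-dimensional module $S/\mm^2$. A proof of Conjecture~\ref{conj:dimension-free} along these lines would have to keep more of each parallelepiped than one of its corners.

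Over $\CC$, Grebennikov and Kwan~\cite{GK25} improve on the exponent $k/2$ when $V$ is irreducible and not an affine subspace. Our argument sees only the dimension and degree of $V$, so it cannot give such a saving. It would be interesting to know whether one holds in characteristic $p$, in the whole range where $b$ is much smaller than $p^2$.

Finally, the shrinking in Section~\ref{sec:frobenius} uses the dilations of $K^d$. We do not know whether there is an analogue of Theorem~\ref{thm:comparison} for algebraic tori or abelian varieties, which have no dilations.

\end{document}
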